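\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\ol}{\overline}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Essential normality without stable division]{Essential normality without stable division: analytic submodules and the endpoint exponent}
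\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cH_d^{(t)}$ ($t\in\mathbb R$) be the scale of Hilbert spaces on the unit ball that contains the Bergman, Hardy and Drury--Arveson spaces. Consider a submodule of $\cH_d^{(t)}\otimes\bC^r$ generated by finitely many functions holomorphic near the closed ball, whose zero variety has dimension at most $\kappa$, where $\kappa\ge1$. We prove that the commutators of the quotient lie in the weak Schatten class $\cL^{\kappa,\infty}$, and those of the submodule in $\cL^{d,\infty}$. The same holds for the submodule of functions vanishing on an analytic set defined near the closed ball, with no smoothness or transversality assumption. We then exhibit a prime ideal in four variables that fails the approximate stable division property.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

\subsection{The basic setting}

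A commuting tuple $(S_1,\dots,S_d)$ of bounded operators makes a Hilbert space into a {\em Hilbert module} over $\bC[z]=\bC[z_1,\dots,z_d]$. The module is {\em $p$-essentially normal} if every $[S_i^*,S_j]$ is in the Schatten class $\cL^p$. We call it {\em $(p,\infty)$-essentially normal} if every $[S_i^*,S_j]$ is in $\cL^{p,\infty}$, the class of compact operators whose $n$th singular value is $O(n^{-1/p})$. This implies $q$-essential normality for all $q>p$.

A closed submodule $N$ carries the restrictions of the $S_j$, and the quotient $N^\perp$ carries their compressions. Let $P_N$ be the orthogonal projection onto $N$ and put $T_j=P_NS_j|_{N^\perp}$. The commutators of $N$ and of $N^\perp$ are, respectively,
\begin{equation}\label{eq:blocks}
P_N[S_i^*,S_j]|_N+T_jT_i^*\qquad\text{and}\qquad P_N^\perp[S_i^*,S_j]|_{N^\perp}-T_i^*T_j .
\end{equation}

\subsection{The scale $\cH_d^{(t)}$}

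Let $\bB$ be the unit ball of $\bC^d$, let $dv$ be Lebesgue measure, and put $\delta(z)=1-|z|^2$ and $R=\sum z_i\partial_i$. Write $\bH_n$ for the homogeneous polynomials of degree $n$. For $f=\sum f_n$ with $f_n\in\bH_n$, set
\[
\|f\|_t^2=\sum_n c_{n,t}\|f_n\|^2_{H^2_d},\qquad
c_{n,t}=\begin{cases}n!/\prod_{i=1}^n(d+t+i),&t>-d-1,\\ (n+1)^{-d-t},&t\le -d-1,\end{cases}
\]
where $H^2_d$ is the Drury--Arveson space. This norm defines $\cH_d^{(t)}$, and $S_j$ is multiplication by $z_j$. For $t>-d-1$ the reproducing kernel is $(1-\ip zw)^{-d-t-1}$. For $t>-1$, $\|f\|_t^2$ is a constant multiple of $\int_\bB|f|^2\delta^t\,dv$. In all cases $c_{n,t}\asymp(n+1)^{-d-t}$, so $\|f\|_t\asymp\|(1+R)^kf\|_{t+2k}$. The same notation is used for $\bC^r$-valued functions. The letters $C,c$ denote positive constants that may change from line to line.

Let $S^*_{j,\tau}$ be the adjoint of $S_j$ in $\cH_d^{(\tau)}$, and $S_j^*=S^*_{j,t}$. On $\bH_n$ we have $S^*_{j,\tau}=\omega_n\partial_j$, where $\omega_n=c_{n,\tau}/(nc_{n-1,\tau})=n^{-1}+O(n^{-2})$. Hence
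\begin{equation}\label{eq:ambient}
\big\|[S_i^*,S_j]|_{\bH_n}\big\|\le\frac{C}{n+1},\qquad \|(S^*_{j,\tau}-S_j^*)f\|_t\le C\|f\|_{t+1}.
\end{equation}
For $\tau>-1$, $S^*_{j,\tau}f$ is the Bergman projection of $\bar z_jf$. The squared distance between these two functions is $\ip{[S^*_{j,\tau},S_j]f}{f}_\tau$, and therefore
\begin{equation}\label{eq:hankel}
\int_\bB|S^*_{j,\tau}f-\bar z_jf|^2\delta^\tau dv\le C\|f\|^2_{\tau+1}.
\end{equation}
By Fatou's lemma this extends from polynomials to all $f\in\cH_d^{(\tau+1)}$.

\subsection{Analytic submodules}

Let $F$ be an $r\times r'$ matrix of functions holomorphic near $\ol\bB$. Its columns generate a coherent subsheaf $\cM\subseteq\cO^r$. The space $\cM(U)$ of sections over an open set $U$ is closed under locally uniform convergence. The {\em zero variety} of $F$ is the support of $\cO^r/\cM$, that is, $V=\{z:\operatorname{rank}F(z)<r\}$.

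\begin{definition}
A closed submodule $N\subseteq\cH_d^{(t)}\otimes\bC^r$ is {\em analytic}, with defining matrix $F$, if $N$ contains the columns of $F$ and $N\subseteq\cM(\bB)$.
\end{definition}

The closed submodule generated by the columns of $F$ is analytic. So is the submodule of all functions vanishing on $V\cap\bB$, for any analytic set $V$ defined near $\ol\bB$: take for $F$ a row of generators of the ideal sheaf of $V$.

We fix $s_*>0$ such that $F$ is holomorphic near the closure of $\Omega=e^{s_*}\bB$. Put $(\Lambda_sf)(z)=f(e^sz)$, and let $\cM_s$ be the sheaf generated by the columns of $\Lambda_sF$. By Cartan's Theorem B, a section of $\cM$ over $e^s\bB$ has the form $Fg$ with $g$ holomorphic there. Approximating $g$ by its Taylor polynomials gives
\begin{equation}\label{eq:inN}
\cM(e^s\bB)\subseteq N\qquad(0<s\le s_*).
\end{equation}

\subsection{What is proved here}

Arveson \cite{Arv} conjectured that submodules of $H^2_d\otimes\bC^r$ generated by polynomials are essentially normal, and Douglas \cite{Dou} proposed $\dim V$ as the critical exponent for the quotient. Principal ideals were treated, in part of the scale, in \cite{DW,FX}. Building on these works and on \cite{Sha}, Biswas and Shalit \cite{BS} proved that for $t>-3$ the closure of an ideal with the approximate stable division property is $p$-essentially normal for $p>d$. They left open whether every ideal has the stable division property.

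The homogeneous conjecture was recently proved, with the endpoint class $\cL^{\dim V,\infty}$, by Bruce and Dor-On \cite{BD} and by Ding, Fang and Tang \cite{DFT1}. The latter authors then treated closures of arbitrary polynomial submodules \cite{DFT2}. For $t\ge-d$ they obtain $p>\dim V$ for the quotient and $p>d$ for the submodule. They note that this does not give the endpoint, which they establish separately for one family of ideals in four variables. For non-polynomial data, the results we know of concern principal submodules of the Bergman space \cite{DGW}, or impose conditions at the sphere such as smoothness and transversality \cite{Ding,DTY,DYW,Wang}.

Our main result, Theorem \ref{thm:main}, says that for every real $t$ and every analytic submodule $N$ with $\dim V\le\kappa$, the quotient is $(\kappa,\infty)$-essentially normal and $N$ is $(d,\infty)$-essentially normal. This removes both hypotheses from the theorem of \cite{BS}. It goes beyond \cite{DFT2} in reaching the endpoint, in allowing analytic generators and vanishing submodules, and in covering all $t$. Our second result, Theorem \ref{thm:example}, answers the question from \cite{BS} in the negative.

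Several ingredients have close predecessors. Section \ref{sec:division} is a version of H\"ormander's cohomology with bounds \cite[Section 7.6]{Hor}. Uniform division, sampled metrics on syzygies and $\db$-estimates were combined in this way on projective space in \cite{DFT1}. Estimating $P_N^\perp S_j^*$ by the norm $\|\cdot\|_{t+1}$ goes back to \cite{DW,FX}. Two further ideas appear, for polynomial ideals, in \cite{DFT2}: rescaled ideals are nearly invariant under normal translation away from a complex tangential set, and near that set one should approximate $\bar z_j$ holomorphically. The main additions here are the division lemma for analytic sheaves (Lemma \ref{lem:local}), a Littlewood--Paley decomposition inside the submodule (Proposition \ref{prop:good}), and holomorphic cutoffs with no loss in the exponent (Lemma \ref{lem:cutoff}).

\section{Local and global division in weighted Bergman spaces}\label{sec:division}

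For $a\in\bB$ and $y=\delta(a)^{1/2}$, put
\begin{equation}\label{eq:L}
L_a=y\Big(I-\frac{aa^*}{1+y}\Big),\qquad L_a^{-1}=\frac1y\Big(I+\frac{aa^*}{y(1+y)}\Big),\qquad A_a(w)=a+L_aw .
\end{equation}
Thus $L_a$ multiplies $a$ by $\delta(a)$ and $a^\perp$ by $\delta(a)^{1/2}$. Normalize the Bergman metric so that a vector $\xi$ at $a$ has length $|L_a^{-1}\xi|$, and let $B(a,\rho)$ denote its balls. The involution of $\bB$ exchanging $0$ and $a$ is $w\mapsto A_a(-w/(1-\ip wa))$, so
\[
A_a(\tfrac\rho2\bB)\subseteq B(a,\rho)\subseteq A_a(2\rho\bB)\subseteq\bB\qquad(0<\rho\le\tfrac18).
\]
We recall some standard facts \cite{Rud,Zhu}. Holomorphic self-maps of $\bB$ do not increase the Bergman distance. For $z$ in a ball of fixed radius about $a$ we have $\delta(z)\asymp|1-\ip za|\asymp\delta(a)$ and $|z-a|^2\le C\delta(a)$. For holomorphic $g$, the square of $g^*(a)=\sup_{B(a,1/8)}|g|$ is at most $C$ times the mean of $|g|^2$ over $B(a,1)$. Consequently
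\begin{equation}\label{eq:submean}
\int_U(g^*)^2\delta^\tau dv\le C\int_{U'}|g|^2\delta^\tau dv,
\end{equation}
where $U'$ is the Bergman $1$-neighborhood of $U$.

Let $K$ be a positive integer. A family $(|\cdot|_a)_{a\in\bB}$ of Hilbert norms on a finite dimensional normed space is {\em $K$-regular} if
\[
K^{-1}\delta(a)^K|x|\le|x|_a\le K|x|,\qquad |x|_a\le K|x|_b\quad\text{for }b\in B(a,1).
\]
Given an integer $m$, let $J_af$ be the Taylor polynomial of degree $m$ of $f\circ A_a$ at $0$. If $f$ takes values in a space with a regular family of norms, $\|J_af\|$ denotes the $\ell^2$ norm of the coefficients, each measured in $|\cdot|_a$.

The next lemma replaces stable division. The generators may vary with the point, but they stay in one finite dimensional space.

\begin{lemma}\label{lem:local}
Given $F$ and $K$, there are a finite dimensional space $E$ of sections of $\cM$ near $\ol\Omega$, an integer $m$, and constants $K'$, $C$, $C_\rho$ and $\gamma\in(0,1)$, such that the following hold for every $K$-regular family on $\bC^r$ and every $s\in[0,s_*]$.
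\begin{enumerate}
\item The norms $|f|_a:=\|J_a\Lambda_sf\|$ form a $K'$-regular family on $E$. On the convex set $\{w:e^sA_a(w)\in\Omega\}$, the derivatives of order $m+1$ of $(\Lambda_sf)\circ A_a$ have $|\cdot|_a$-norm at most $C\delta(a)|f|_a$.
\item If $0<\rho\le1/8$ and $h\in\cM_s(B(a,\rho))$ is bounded, then on $B(a,\gamma\rho)$ it is a finite sum $\sum u_i\Lambda_sf_i$, with $u_i$ holomorphic, $f_i\in E$, and
\[
\sum_i|f_i|_a\sup|u_i|\le C_\rho\sup_{B(a,\rho)}|h|_a .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the two division lemmas in the appendix. Write $\delta=\delta(a)$, and let $h$ be as in (2) with $\sup|h|_a=1$. Apply Lemma \ref{lem:tempered} to the ellipsoid $e^sA_a(\frac\rho2\bB)$. We get $h=(\Lambda_sF)g$ on $Q=A_a(\frac\rho4\bB)$, with $|g|\le C_\rho\delta^{-n}$ for an integer $n$ depending only on $F$ and $K$.

Let $\tilde F$ be the Taylor polynomial of degree $2n$ of $\Lambda_sF$ at $a$. Since $\operatorname{diam}Q\le\delta^{1/2}$, we have $\|\Lambda_sF-\tilde F\|\le C\delta^n$ on $Q$. Thus $|\delta^ng|+|\tilde Fg|_a\le C_\rho$ on $Q$. Identify $Q$ affinely with $\bB$, and $(\bC^r,|\cdot|_a)$ with Euclidean space. Lemma \ref{lem:poly}, applied to $P=\delta^{-n}\tilde F$ and to $\delta^ng$, gives $\delta^ng=\sum u_ip_i$ on $B(a,\gamma\rho)$, where
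\[
\deg p_i\le m',\qquad |p_i|+|Pp_i|_a\le1\ \text{ on }Q,\qquad\sum\sup|u_i|\le C_\rho .
\]
Here $m'$ and $\gamma$ depend only on $n$ and the dimensions. Put $E=\{Fp:\deg p\le m'\}$, and define $f_i\in E$ by $\Lambda_sf_i=\delta^{-n}(\Lambda_sF)p_i$. Then $h=\sum u_i\Lambda_sf_i$, and the values of $\Lambda_sf_i$ on $Q$ have $|\cdot|_a$-norm at most $C$. Cauchy's estimates now give (2), for any fixed $m$.

To choose $m$, fix a norm on $E$. At each $z\in\ol\Omega$ some finite jet is injective on $E$, and this is an open condition on $z$. By compactness there is $m_0$ with $\sum_{|\alpha|\le m_0}|\partial^\alpha f(z)|\ge c|f|$ on $\ol\Omega$. Take $m=2(m_0+K)+1$. Since $\|L_a^{-1}\|\le\delta^{-1}$, we have $c\delta^{m_0+K}|f|\le|f|_a\le C|f|$. Since $\|L_a\|\le\delta^{1/2}$, the derivatives of order $m+1$ are at most $C\delta^{m_0+K+1}|f|\le C\delta|f|_a$.

By Taylor's formula and Cauchy's estimates, it follows that $|f|_a\asymp\sup_{z\in B(a,\rho)}|\Lambda_sf(z)|_a$ for each fixed $\rho\le1/8$. If $b\in B(a,1/16)$, then $B(a,1/16)\subseteq B(b,1/8)$, so $|f|_a\le C|f|_b$. Iterating along a geodesic completes the proof of (1).
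\end{proof}

We shall use the following $L^2$ theorem \cite[Chapter VIII]{Dem}. Let $(X,\omega)$ be a complete K\"ahler manifold of dimension $d$, with a Hermitian holomorphic vector bundle whose curvature is at least $\omega\otimes I$ in the sense of Nakano. Then every smooth $\db$-closed $(d,k)$-form $g\in L^2$ with values in the bundle, $k\ge1$, equals $\db v$ for a smooth $v$ with $\|v\|\le\|g\|$.

\begin{proposition}\label{prop:global}
There is $\tau_0>0$ such that for all $\tau\ge\tau_0$ and $0<\rho\le1/8$ there is a constant $C$ with the following property. Let $s\in[0,s_*]$, let $u:\bB\to\bC^r$ be holomorphic, and let $\phi$ be measurable. Suppose that for each $a\in\bB$ there is $q\in\cM_s(B(a,\rho))$ with $|u-q|\le\phi(a)$ on $B(a,\rho)$. Then there is $H\in\cM_s(\bB)$ with
\[
\|u-H\|_\tau^2\le C\int_\bB\phi^2\delta^\tau dv .
\]
\end{proposition}

\begin{proof}
Start with Euclidean $E_0=\bC^r$ and $F_0=F$. Given a matrix $F_k$ with $E_k$-valued columns, let $E_{k+1}$ be the space provided by Lemma \ref{lem:local}, and let $\pi_k(z):E_{k+1}\to E_k$ be evaluation at $z$. By the theorems of Oka and Cartan, the sheaf $\ker\pi_k$ is generated near $\ol\Omega$ by the columns of a matrix $F_{k+1}$. We stop at $E_d$. The norms on these spaces depend on $s$, but their regularity constants do not. Write $\pi$ for any of the maps $\Lambda_s\pi_k$. Then $\pi$ is pointwise contractive and $\pi^2=0$.

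A regular family is uniformly equivalent to the smooth metric $\sum_i\psi_i(z)|x|^2_{b_i}$, where $(b_i)$ is a fixed Bergman lattice and $(\psi_i)$ is an associated partition of unity with bounded invariant derivatives. In the chart $A_a$ and in a frame orthonormal for $|\cdot|_a$, this metric, its inverse and its first two derivatives are bounded at $0$. Its curvature is therefore bounded with respect to $\omega=-i\partial\db\log\delta$. Multiplying the metric by $\delta^\tau$ adds $\tau\omega\otimes I$ to the curvature. Hence, for $\tau\ge\tau_0$, the $\db$-equation for $E_k$-valued $(0,k)$-forms is solvable with uniform bounds in $L^2(\delta^\tau dv)$. Here forms are measured in the Bergman metric, and they become $(d,k)$-forms on multiplication by $dz_1\wedge\dots\wedge dz_d$.

Let $\gamma$ be the least of the constants in our applications of Lemma \ref{lem:local}. Put $\rho_k=(\gamma/2)^k\rho/2$ and $\rho'=\rho_d/8$. Take a maximal $\rho'$-separated set $(a_i)$, and a partition of unity $(\chi_i)$ with $\chi_i$ supported in $B(a_i,2\rho')$ and $|\db\chi_i|\le C$. Let $\eta_i^2$ be the mean of $\phi^2$ over $B(a_i,\rho')$. The hypothesis, used at a point of this ball where $\phi\le\eta_i$, gives $c^0_i\in\cM_s(B(a_i,\rho_0))$ with $|u-c_i^0|\le\eta_i$.

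Consider the tuples $I=(i_0,\dots,i_k)$ whose points are within $4\rho'$ of one another. For $1\le k\le d$ we construct holomorphic maps $c^k_I:B(a_{i_0},\rho_k)\to E_k$ with
\[
\pi c^k_I=\sum_{l=0}^k(-1)^lc^{k-1}_{i_0\dots\widehat{i_l}\dots i_k},\qquad |c_I^k|_{a_{i_0}}\le C\sum_{i\in I}\eta_i .
\]
Indeed, the alternating sum is defined on $B(a_{i_0},\rho_{k-1}/2)$ and is bounded there by $C\sum_{i\in I}\eta_i$. It is a section of $\cM_s$ if $k=1$, and of $\ker\pi$ if $k>1$. So Lemma \ref{lem:local}(2) provides $c^k_I$. Now put
\[
\alpha_k=\sum_I c_I^k\,\chi_{i_0}\db\chi_{i_1}\wedge\dots\wedge\db\chi_{i_k}\qquad(0\le k\le d).
\]
Since $\sum\chi_i=1$ and $\sum\db\chi_i=0$, we have $\pi\alpha_{k+1}=\db\alpha_k$. By bounded overlap, the norms of $u-\alpha_0,\alpha_1,\dots,\alpha_d$ in $L^2(\delta^\tau dv)$ are at most $C$ times that of $\phi$.

Put $v_d=0$, and solve $\db v_{k-1}=\alpha_k-\pi v_k$ with bounds, for $k=d,\dots,1$. The right side is closed for $k=d$ because of its degree. It is closed at the following steps because
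\[
\db(\alpha_{k-1}-\pi v_{k-1})=\pi\alpha_k-\pi(\alpha_k-\pi v_k)=0 .
\]
Thus $H=\alpha_0-\pi v_0$ is holomorphic and satisfies the estimate. Locally, $H$ is a combination of sections of $\cM_s$ with smooth coefficients. Taking the holomorphic parts of Taylor series shows that each germ of $H$ lies in the formal completion of $\cM_s$. By Krull's intersection theorem it lies in $\cM_s$.
\end{proof}

\section{Decomposition of the submodule in the spaces $\cH_d^{(t)}$}

From now on $E$, $m$ and $\gamma$ are given by Lemma \ref{lem:local} for the Euclidean norm on $\bC^r$, and that lemma is used with $s=0$. In the space of $\bC^r$-valued polynomials of degree at most $m$, let $\Pi_a$ be the orthogonal projection onto $J_aE$. Put
\[
\partial_a=\sum_i a_i\frac{\partial}{\partial w_i},\qquad\beta(a)=\|(1-\Pi_a)\partial_a\Pi_a\|,\qquad Z_\theta=\{a\in\bB:\beta(a)\ge\theta\}.
\]
The function $\beta$ is bounded. It measures how far $E$, viewed near $a$, is from being invariant under normal translations. We call $Z_\theta$ the {\em exceptional set}.

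\begin{lemma}\label{lem:dilate}
For every $K$ there is $C$ with the following property. If $g\in\cM(\bB)$, $b\in\bB$ and $0<s\le\min(s_*,K\delta(b))$, then there is $q\in\cM_s(B(b,\gamma/8))$ with
\[
|g-q|\le C\Big(\frac{s\beta(b)}{\delta(b)}+s\Big)g^*(b)\qquad\text{on }B(b,\gamma/8).
\]
\end{lemma}

\begin{proof}
Write $\delta=\delta(b)$, $\beta=\beta(b)$ and $\eta=(e^s-1)/\delta\le C$. By Lemma \ref{lem:local}(2) it suffices to find, for $f\in E$ with $|f|_b=1$, some $\tilde f\in E$ with $|\Lambda_s\tilde f-f|\le C\eta(\beta+\delta)$ on $B(b,1/8)$.

Let $p=J_bf$ and $Y=\Pi_b\partial_b\Pi_b$, and define $\tilde f$ by $J_b\tilde f=\tilde p:=e^{-\eta Y}p$. Then $\|\tilde p-p\|\le C\eta$. The derivative of $x\mapsto e^{x\partial_b}e^{-xY}p$ is $e^{x\partial_b}(1-\Pi_b)\partial_b\Pi_be^{-xY}p$, so
\[
\|\tilde p(\cdot+\eta b)-p\|\le C\eta\beta .
\]
We have $e^sA_b(w)=A_b(w')$, where $w'=w+\eta b+\eta\delta w$. Write $f\circ A_b=p+\psi$ and $\tilde f\circ A_b=\tilde p+\tilde\psi$. For $|w|\le1/4$,
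\[
(\Lambda_s\tilde f-f)(A_bw)=[\tilde p(w')-p(w)]+[\tilde\psi(w')-\tilde\psi(w)]+[\tilde\psi(w)-\psi(w)].
\]
The first bracket is $O(\eta\beta+\eta\delta)$. The other two are $O(\eta\delta)$, by Taylor's formula and Lemma \ref{lem:local}(1) applied to $\tilde f$ and to $\tilde f-f$.
\end{proof}

\begin{proposition}\label{prop:good}
Let $t\in\mathbb R$, and let $N$ be analytic with defining matrix $F$. There are $\theta>0$, a Bergman neighborhood $Z^*$ of $Z_\theta$ of finite radius, and a constant $C$, such that with
\[
[h]_\nu^2:=\|h\|_\nu^2+\int_{Z^*}|h|^2\delta^\nu dv
\]
we have $\|P_N^\perp S_j^*h\|_t\le C[h]_{t+1}$ for every $h\in\cM(\bB)$ with $[h]_t<\infty$.
\end{proposition}

\begin{proof}
Fix $\tau>\max(\tau_0,t)+1$ and an integer $\ell$ with $2\ell>\tau-t$. Let $\lambda\ge2$ be a number to be chosen. Put $\theta=\lambda^{-\ell}$, $s_0=\min(\theta,s_*/(2\ell))$ and $s_k=s_0\lambda^{-k}$. Define
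\[
\|f\|_{(k)}=\|\Lambda_{s_k}f\|_\tau,\qquad \Phi_k=1-(1-\Lambda_{-2s_k})^\ell=\sum_{l=1}^\ell(-1)^{l-1}\binom\ell l\Lambda_{-2ls_k}.
\]
Then $\|f\|_\tau\le\|f\|_{(k)}\le\|f\|_{(k-1)}$. On $\bH_n$ the operator $\Phi_k$ is a scalar, and
\begin{equation}\label{eq:mult}
0\le\Phi_k\le\ell e^{-2ns_k},\qquad0\le1-\Phi_k\le\min(1,2ns_k)^\ell .
\end{equation}
Let $H_k$ be the element of $\cM(e^{s_k}\bB)$ nearest to $\Phi_kh$ in $\|\cdot\|_{(k)}$. With $h_n$ denoting the homogeneous parts of $h$, put
\[
e_k=\Phi_kh-H_k,\qquad x_k=\|e_k\|_{(k)},\qquad y_k^2=\sum_n\min(1,ns_k)^{2\ell}\|h_n\|_\tau^2 .
\]
Throughout the proof $\nu\in\{t,t+1\}$. Since $0<\tau-\nu<2\ell$, summing geometric series gives
\begin{equation}\label{eq:y}
\sum_ks_k^{\nu-\tau}y_k^2\le C\|h\|_\nu^2 .
\end{equation}

{\em Step 1: a recursion for $x_k$.} In this step the constants do not depend on $\lambda$. Let $k\ge1$ and $s=s_k$. Put $g=h-H_{k-1}\in\cM(\bB)$ and $v=(1-\Phi_k)H_{k-1}$, so that
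\begin{equation}\label{eq:split}
\Phi_kh=H_{k-1}+\Phi_kg-v .
\end{equation}
Substitute $H_{k-1}=\Phi_{k-1}h-e_{k-1}$ in the definitions of $g$ and $v$. Using \eqref{eq:mult} and the inequality $(2ns)^\ell e^{ns-n\lambda s}\le C\lambda^{-\ell}$, we get
\begin{equation}\label{eq:gv}
\|g\|_\tau\le Cy_{k-1}+x_{k-1},\qquad\|v\|_{(k)}\le Cy_{k-1}+C\theta x_{k-1}.
\end{equation}

We estimate the distance from $u=\Lambda_s\Phi_kh$ to $\cM_s$ on each ball $B(a,\gamma/8)$. For $1\le l\le\ell$, the map $z\mapsto e^{-(2l-1)s}z$ sends this ball into $B(b_l,\gamma/8)$, where $b_l=e^{-(2l-1)s}a$. Composition with this map takes sections of $\cM_{2ls}$ to sections of $\cM_s$. We have $\delta(b_l)\ge\max(s,\delta(a))$. The points $b_l$ lie on one ray at comparable depths, so their mutual Bergman distances are at most some $C_\ell$. Let $Z^*$ be the $(C_\ell+2)$-neighborhood of $Z_\theta$.

Suppose first that $s\beta(b_l)\le\theta\delta(b_l)$ for all $l$. Apply Lemma \ref{lem:dilate} to $g$ at $b_l$, with $2ls$ in place of $s$. By \eqref{eq:split}, and since $s\le\theta$, the distance is at most
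\[
\phi(a)=C\theta\sum_lg^*(b_l)+(\Lambda_sv)^*(a).
\]
Otherwise, some $b_l$ lies in $Z_\theta$ and satisfies $\delta(b_l)\le Cs/\theta$. In that case we approximate $u$ by $0$ and take $\phi(a)=C\sum_lh^*(b_l)$.

Proposition \ref{prop:global}, together with \eqref{eq:submean} and \eqref{eq:gv}, now gives
\begin{equation}\label{eq:rec}
x_k\le C_0(\theta x_{k-1}+y_{k-1}+w_k),\qquad w_k^2=\int_{Z^*\cap\{\delta\le Cs_k/\theta\}}|h|^2\delta^\tau dv .
\end{equation}

{\em Step 2: the decomposition.} Fix $\lambda$ so large that $C_0\lambda^{-\ell}\lambda^{(\tau-t)/2}\le1/2$. After multiplying \eqref{eq:rec} by $s_k^{(\nu-\tau)/2}$, the coefficient of $s_{k-1}^{(\nu-\tau)/2}x_{k-1}$ is at most $1/2$. Also $x_0\le C\|h\|_\tau$, and $\sum_ks_k^{\nu-\tau}w_k^2\le C\int_{Z^*}|h|^2\delta^\nu dv$. Iterating the recursion and using \eqref{eq:y}, we obtain $\sum_ks_k^{\nu-\tau}x_k^2\le C[h]^2_\nu$.

Put $\Delta_0=H_0$ and $\Delta_k=H_k-H_{k-1}$. Then $\|\Delta_0\|_{(0)}\le C\|h\|_\tau$, and \eqref{eq:mult} gives $\|\Delta_k\|_{(k)}\le x_k+x_{k-1}+Cy_{k-1}$. Therefore
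\begin{equation}\label{eq:LP}
\sum_ks_k^{\nu-\tau}\big(x_k^2+\|\Delta_k\|_{(k)}^2\big)\le C[h]_\nu^2 .
\end{equation}
For $\sigma>t$ we have $\sum_ks_k^{\sigma-t}e^{-2ns_k}\le C(n+1)^{t-\sigma}$. The Cauchy--Schwarz inequality in each degree then gives, for any functions $f_k$,
\begin{equation}\label{eq:synth}
\Big\|\sum_kf_k\Big\|_t^2\le C\sum_ks_k^{t-\sigma}\|\Lambda_{s_k}f_k\|_\sigma^2 .
\end{equation}
Taking $\sigma=\tau$ here and $\nu=t$ in \eqref{eq:LP} shows that $\|e_k\|_t\to0$. Hence $\|H_k-h\|_t\to0$.

{\em Step 3: the adjoint.} Let $D=S^*_{j,\tau-1}$ and $f=\Lambda_{s_k}\Delta_k\in\cM_{s_k}(\bB)$. On $B(a,1/8)$, the function $|Df-\bar a_jf|^2$ is at most $C$ times the mean of $|Df-\bar z_jf|^2+\delta|f|^2$ over $B(a,1)$. By Proposition \ref{prop:global} and \eqref{eq:hankel}, $Df$ is within $C\|f\|_\tau$ of $\cM_{s_k}(\bB)$ in the norm $\|\cdot\|_{\tau-1}$. Since $D\Lambda_s=e^s\Lambda_sD$, it follows from \eqref{eq:inN} that there is $e_k'$ with
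\[
D\Delta_k-e_k'\in N,\qquad\|\Lambda_{s_k}e_k'\|_{\tau-1}\le C\|\Delta_k\|_{(k)} .
\]
By \eqref{eq:synth} with $\sigma=\tau-1$ and \eqref{eq:LP} with $\nu=t+1$,
\[
\|P_N^\perp DH_k\|_t\le\Big\|\sum_{i\le k}e_i'\Big\|_t\le C[h]_{t+1}.
\]
Let $k\to\infty$, and use \eqref{eq:ambient} to replace $D$ by $S_j^*$.
\end{proof}

\section{Holomorphic cutoffs for the exceptional set}

For $t\le-1$ the integral in $[h]_t$ need not be controlled by $\|h\|_t$. We shall remove it by means of a multiplier that is small on $Z^*$. Such multipliers exist because $Z_\theta$ is almost complex tangential.

We use a theorem of Kurdyka and Orro \cite[Proposition 3]{KO}; see also \cite{KP}. For every $\eta>0$, a bounded subanalytic set $X\subset\mathbb R^n$ is a finite union of pieces, such that any two points $x,x'$ of one piece are joined by a curve in $\ol X$ of length at most $(1+\eta)|x-x'|$.

\begin{lemma}\label{lem:geometry}
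Let $\theta,\eta>0$. There is $C_1$ such that $Z_\theta$ is a finite union of sets $Z$ satisfying
\begin{equation}\label{eq:flat}
|\im\ip ab|\le\eta|a-b|^2+C_1(\delta(a)+\delta(b))\qquad(a,b\in Z).
\end{equation}
\end{lemma}

\begin{proof}
Put $y=\delta(a)^{1/2}$, $\hat a=(a,y,y\Pi_a)$ and $\hat Z=\{\hat a:a\in Z_\theta\}$. This bounded set is defined by semialgebraic operations from the restrictions to $\ol\bB$ of functions analytic near $\ol\bB$. It is therefore subanalytic \cite{DM}.

Let $a$ move along a $C^1$ curve in $Z_\theta$, and let $f\in E$. The derivative of $f\circ A_a$ is obtained by applying to it the vector field $(L_a^{-1}\dot a+L_a^{-1}\dot L_aw)\cdot\partial_w$. By \eqref{eq:L}, this field equals $\frac{\ip{\dot a}a}{y^2(1+y)}\partial_a$ plus an affine field with coefficients $O((|\dot a|+|\dot y|)/y)$. The Taylor coefficients of $f\circ A_a$ of order $m+1$ are $O(y^2\|J_af\|)$, by Lemma \ref{lem:local}(1). Hence
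\[
(J_af)^{\textstyle\cdot}=\frac{\ip{\dot a}a}{y^2(1+y)}\,\partial_aJ_af+O\Big(\frac{|\dot a|+|\dot y|}y\|J_af\|\Big).
\]
Differentiating $\Pi_aJ_af=J_af$ gives $(1-\Pi_a)(J_af)^{\textstyle\cdot}=\dot\Pi_aJ_af$. Since $\beta(a)\ge\theta$, we conclude that
\begin{equation}\label{eq:contact}
|\ip{\dot a}a|\le Cy\big(y\|\dot\Pi_a\|+|\dot a|+|\dot y|\big)\le Cy\,|\dot{\hat a}| .
\end{equation}
Take a finite Whitney stratification of the closure of $\hat Z$ compatible with $\hat Z$. By Whitney's condition (a), the inequality $|\ip{\dot a}a|\le Cy|\dot{\hat a}|$ passes to the tangent vectors of every stratum. A Lipschitz curve is almost everywhere tangent to the stratum it is in. So the inequality holds almost everywhere along every Lipschitz curve in the closure of $\hat Z$.

Let $0<\sigma<1$, and decompose $\hat Z$ by the Kurdyka--Orro theorem with constant $1+\sigma^2$. Let $\hat a,\hat b$ lie in one piece. Put $l=|\hat a-\hat b|$ and $y_0=\delta(a)^{1/2}+\delta(b)^{1/2}$, so that $l\le|a-b|+Cy_0$. Join the two points by a curve $\hat z:[0,1]\to\ol{\hat Z}$ of constant speed at most $(1+\sigma^2)l$. Then $\int_0^1|\dot{\hat z}-(\hat b-\hat a)|^2\le3\sigma^2l^2$, so $\hat z$ stays within $2\sigma l$ of the linearly parametrized segment. In particular $y\le y_0+2\sigma l$ along the curve.

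Write the first component of $\hat z$ as $z=p+v$, where $p$ is the segment from $a$ to $b$. Then $|v|\le2\sigma l$, and $v$ vanishes at both ends. Integration by parts gives
\[
\im\int_0^1\ip{\dot z}z=\im\int_0^1\big(\ip{\dot p}p+\ip{\dot z}v-\ip v{\dot p}\big)=\im\ip ba+O(\sigma l^2).
\]
With \eqref{eq:contact} this yields $|\im\ip ab|\le C(y_0l+\sigma l^2)$, where $C$ does not depend on $\sigma$. For small $\sigma$, \eqref{eq:flat} follows.
\end{proof}

The following construction uses sums of powers of the Cauchy kernel, a device familiar from peak interpolation \cite[Chapter 10]{Rud}.

\begin{lemma}\label{lem:cutoff}
Let $Z^*$ be as in Proposition \ref{prop:good}, and fix $j$ and an integer $k\ge1$. There is $C$ such that for every $\eps\in\{1,\frac12,\frac14,\dots\}$ there are holomorphic functions $X,G$ on $\bB$ satisfying, for $0\le l\le k$,
\begin{enumerate}
\item $|R^lX|+|R^lG|\le C\eps^{-l}$ on $\bB$;
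\item $|\bar z_jR^l(1-X)-R^lG|\le C\eps^{1/2-l}$ on $\bB$;
\item $|X|\le C\min(1,\delta/\eps)^k$ on $Z^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mu(z,a)=|1-\ip za|$. Recall that $\mu^{1/2}$ satisfies the triangle inequality on $\ol\bB$ \cite[Section 5.1]{Rud}, and that
\[
2\re(1-\ip za)=\delta(z)+\delta(a)+|z-a|^2 .
\]
Apply Lemma \ref{lem:geometry} with a small $\eta\le1/8$ depending only on $d$, and assume $C_1\ge1$. We first treat one nonempty piece $Z$. Put $\mu(z)=\inf_{a\in Z}\mu(z,a)\ge\delta(z)/2$.

For each dyadic $\eps$, choose a maximal subset $Y_\eps$ of $\{a\in Z:C_1\delta(a)\le\eta\eps\}$ whose distinct points satisfy $\mu(a,b)\ge\eps$. Set
\[
p_{\eps,a}(z)=\Big(\frac{\eps}{\eps+1-\ip za}\Big)^{d+3},\qquad W_\eps=\sum_{a\in Y_\eps}p_{\eps,a}.
\]
The sets $\{\zeta\in\partial\bB:\mu(\zeta,a)<\eps/4\}$, $a\in Y_\eps$, are disjoint and have measure comparable to $\eps^d$. So for $x\ge1$, at most $Cx^d$ points of $Y_\eps$ satisfy $\mu(z,a)\le x\eps$. Since $|R^lp_{\eps,a}(z)|\le C\eps^{-l}(1+\mu(z,a)/\eps)^{-d-3-l}$, it follows that
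\begin{equation}\label{eq:sum}
\sum_{a\in Y_\eps}\Big(1+\frac{\mu(z,a)}\eps\Big)|R^lp_{\eps,a}(z)|\le\frac{C\eps}{(\eps+\mu(z))^{l+1}} .
\end{equation}

We claim that for some $c_1>0$,
\begin{equation}\label{eq:sector}
|W_\eps(z)|\ge c\quad\text{and}\quad|\arg W_\eps(z)|\le\pi/8\qquad\text{whenever }\mu(z)\le c_1\eps .
\end{equation}
Pick $b\in Z$ with $\mu(z,b)\le2c_1\eps$. If $c_1$ is small, then $C_1\delta(b)\le\eta\eps$. For $a\in Y_\eps$, put $x=\re(\eps+1-\ip ba)\ge\eps+|a-b|^2/2$. By \eqref{eq:flat}, $|\im\ip ba|\le2\eta x$. Moreover
\[
|\ip{z-b}a|\le\mu(z,b)+\delta(b)+|z-b||a-b|\le C\sqrt{c_1}\,x
\]
with an absolute constant $C$. So if $\eta$ and $c_1$ are small, every $p_{\eps,a}(z)$ lies in the sector $|\arg|\le\pi/8$. By maximality, some $a\in Y_\eps$ has $\mu(a,b)<\eps$. For this $a$ we have $\mu(z,a)\le4\eps$ and $|p_{\eps,a}(z)|\ge5^{-d-3}$. This proves \eqref{eq:sector}.

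Now fix $\eps$, and let $U=\sum_{\eps'\le\eps}W_{\eps'}$, summed over dyadic $\eps'$. By \eqref{eq:sum} the series converges locally uniformly, and
\[
|U|\le C\log(2+\eps/\mu),\qquad|R^lU|\le C\mu^{-l}\quad(l\ge1).
\]
Where $\mu\le c_1\eps$, we have $\re(W_\eps U)\ge c_2\log(\eps/\mu)-C$ for some $c_2>0$. Indeed, each $\eps'\in[\mu/c_1,\eps]$ contributes at least a positive constant by \eqref{eq:sector}, and the smaller $\eps'$ contribute $O(1)$ in total by \eqref{eq:sum}. Put
\[
X=\exp(-kW_\eps U/c_2),\qquad\Psi=\frac{1-X}{W_\eps},\qquad G=\Psi\sum_{a\in Y_\eps}\bar a_jp_{\eps,a}.
\]
The function $\Psi$ is holomorphic, being $U$ times an entire function of $W_\eps U$.

Where $\mu\ge c_1\eps$, we have $|R^lU|+|R^lW_\eps|\le C\eps^{-l}$, so the same bound holds for $X$ and $\Psi$. Where $\mu\le c_1\eps$, we have $|X|\le C(\mu/\eps)^k$ and $|R^l(W_\eps U)|\le C\mu^{-l}$ for $l\ge1$. Hence $|R^lX|\le C(\mu/\eps)^k\mu^{-l}\le C\eps^{-l}$ there, and $|R^l\Psi|\le C\eps^{-l}$ because $|W_\eps|\ge c$. This gives (1). Next,
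\[
\bar z_jR^l(1-X)-R^lG=\sum_{a\in Y_\eps}(\bar z_j-\bar a_j)R^l(\Psi p_{\eps,a}),
\]
and $|z-a|\le\eps^{1/2}(1+\mu(z,a)/\eps)$. So (2) follows from \eqref{eq:sum}. Within bounded Bergman distance of $Z$ we have $\mu\le C\delta$, which gives (3) on the part of $Z^*$ near $Z$.

Finally, let $X_i,G_i$ be the functions obtained for the various pieces. Put $X=\prod_iX_i$ and $G=\sum_iG_i\prod_{i'<i}X_{i'}$. Since $1-X=\sum_i(1-X_i)\prod_{i'<i}X_{i'}$, Leibniz's rule gives (1) and (2), and (3) now holds on all of $Z^*$.
\end{proof}

\section{Essential normality of analytic submodules}

In this section $N\subseteq\cH_d^{(t)}\otimes\bC^r$ is analytic, and $\kappa\in\{1,\dots,d\}$ satisfies $\dim_zV\le\kappa$ for all $z\in V\cap\ol\bB$. Let $P_n$ be the orthogonal projection onto the polynomials of degree at most $n$. Fix an integer $k\ge1$ with $t+2k>-1$.

\begin{proposition}\label{prop:key}
For all $h\in N$ and $n\ge1$,
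\[
\|P_N^\perp S_j^*h\|_t\le Cn^{-1/2}\big(\|h\|_t+n^k\|P_nh\|_t\big).
\]
\end{proposition}

\begin{proof}
Choose a dyadic $\eps$ with $1\le n\eps<2$, and put $\tn f=\sum_{l=0}^k\eps^{l-k}\|R^lf\|_{t+2k}$. In terms of homogeneous parts,
\[
\tn f^2\asymp\sum_i\Big(1+\frac{1}{\eps(i+1)}\Big)^{2k}\|f_i\|_t^2 .
\]
Thus $\|f\|_t\le C\tn f$ and $\|f\|_{t+1}\le C\eps^{1/2}\tn f$, and it suffices to prove $\|P_N^\perp S_j^*h\|_t\le C\eps^{1/2}\tn h$.

Take $X$ and $G$ from Lemma \ref{lem:cutoff}. By (1) and Leibniz's rule, $\tn{Xh}+\tn{Gh}\le C\tn h$. The same bound holds for $(\Lambda_{-s}G)h$, $s>0$. These functions belong to $N$, because the Taylor polynomials of $\Lambda_{-s}G$ converge with all their derivatives on $\ol\bB$. Passing to a weak limit, we get $Gh\in N$.

By (3), on $Z^*$ we have both $|X|^2\le C(\delta/\eps)^{2k}$ and $|X|^2\le C(\delta/\eps)^{2k-1}$. The first bound gives $[Xh]_t<\infty$, and the second gives $[Xh]_{t+1}\le C\eps^{1/2}\tn h$. Since $Xh\in\cM(\bB)$, Proposition \ref{prop:good} yields
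\[
\|P_N^\perp S_j^*(Xh)\|_t\le C\eps^{1/2}\tn h .
\]

It remains to treat $f=(1-X)h$. Let $D=S^*_{j,t+2k}$. Using $Gh\in N$, \eqref{eq:ambient} and the identity $(1+R)^kD=DR^k$, we find
\[
\|P_N^\perp S_j^*f\|_t\le\|S_j^*f-Gh\|_t\le C\big(\|DR^kf-R^k(Gh)\|_{t+2k}+\|f\|_{t+1}+\|Gh\|_{t+1}\big).
\]
The last two terms are at most $C\eps^{1/2}\tn h$. The function in the first term is the Bergman projection of
\[
\bar z_jR^kf-R^k(Gh)=\sum_{l=0}^k\binom kl\big(\bar z_jR^l(1-X)-R^lG\big)R^{k-l}h .
\]
By (2), its norm is also at most $C\eps^{1/2}\tn h$.
\end{proof}

For polynomial submodules the next lemma follows from the growth of the Hilbert function. In general we use Weierstrass division.

\begin{lemma}\label{lem:count}
For every $n\ge1$ there is a closed subspace $Q_n\subseteq N^\perp$, of codimension at most $Cn^\kappa$ in $N^\perp$, such that $\|P_n\xi\|_t\le C2^{-n}\|\xi\|_t$ for $\xi\in Q_n$.
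\end{lemma}

\begin{proof}
Let $z_0\in\ol\bB$. In generic affine coordinates $(w',w'')\in\bC^\kappa\times\bC^{d-\kappa}$ centered at $z_0$, the stalk of $\cO^r/\cM$ is a finite $\bC\{w'\}$-module. Its annihilator therefore contains, for each coordinate of $w''$, a Weierstrass polynomial in that coordinate with coefficients in $\bC\{w'\}$. (If $z_0\notin V$ we take the polynomial $1$.) By Weierstrass division with bounds \cite[Section 6.1]{Hor}, there is a polydisc $\Delta$ about $z_0$ such that every bounded holomorphic $u:\Omega\to\bC^r$ satisfies
\[
u\equiv\sum_\alpha u_\alpha(w')(w'')^\alpha\pmod{\cM(\Delta)},\qquad|u_\alpha|\le C\sup_\Omega|u| .
\]
Here $\alpha$ runs over a fixed finite set, and $u_\alpha$ depends linearly on $u$. Finitely many of the polydiscs $\frac12\Delta$ cover $e^s\ol\bB$, for some $s\in(0,s_*]$.

Let $A$ be a large integer. Let $U_n$ be the space of polynomials $u$ of degree at most $n$ for which all the $u_\alpha$, in all these polydiscs, vanish to order $An$ at $w'=0$. This imposes at most $C(An)^\kappa$ linear conditions. We have $\sup_\Omega|u|\le C^n\|u\|_t$. So, by the Schwarz lemma, we can fix $A$ such that every $u\in U_n$ is within $C2^{-n}\|u\|_t$ of a section of $\cM$ on each $\frac12\Delta$.

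For small $\rho$, each set $e^sB(a,\rho)$ lies in one of the $\frac12\Delta$. Apply Proposition \ref{prop:global} to $\Lambda_su$, and use \eqref{eq:inN} and $\|f\|_t\le C\|\Lambda_sf\|_{\tau_0}$. This gives $\|P_N^\perp u\|_t\le C2^{-n}\|u\|_t$ for $u\in U_n$. Now put $Q_n=\{\xi\in N^\perp:P_n\xi\in U_n\}$. For $\xi\in Q_n$,
\[
\|P_n\xi\|_t^2=\ip{P_N^\perp P_n\xi}{\xi}_t\le C2^{-n}\|P_n\xi\|_t\|\xi\|_t .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:main}
Let $t\in\mathbb R$ and $\kappa\in\{1,\dots,d\}$. Let $N\subseteq\cH_d^{(t)}\otimes\bC^r$ be an analytic submodule whose zero variety has dimension at most $\kappa$ at each of its points in $\ol\bB$. Then $[P_N,S_j]\in\cL^{2\kappa,\infty}$ for all $j$, the quotient $N^\perp$ is $(\kappa,\infty)$-essentially normal, and $N$ is $(d,\infty)$-essentially normal.
\end{theorem}

\begin{proof}
The vectors $\xi\in Q_n$ with $P_N^\perp S_j\xi\in Q_n$ form a subspace of codimension at most $Cn^\kappa$ in $N^\perp$. Take a unit vector $\xi$ in it, and let $h=T_j\xi=S_j\xi-P_N^\perp S_j\xi$. Since $P_nS_j=P_nS_jP_n$, Lemma \ref{lem:count} gives $\|P_nh\|_t\le C2^{-n}$. By Proposition \ref{prop:key},
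\[
\|h\|_t^2=\ip{\xi}{P_N^\perp S_j^*h}_t\le Cn^{-1/2}\big(\|h\|_t+n^k2^{-n}\big),
\]
and so $\|h\|_t\le Cn^{-1/2}$. By the min-max principle, $T_j\in\cL^{2\kappa,\infty}$. The same is then true of $[P_N,S_j]=T_jP_N^\perp$, and the products $T_i^*T_j$ and $T_jT_i^*$ lie in $\cL^{\kappa,\infty}$.

By \eqref{eq:ambient}, $\|[S_i^*,S_j]\xi\|_t\le C(n^{-1}\|\xi\|_t+\|P_n\xi\|_t)$ for every $\xi$. Restricting to $\ker P_n$ shows that $[S_i^*,S_j]\in\cL^{d,\infty}$. Restricting to $Q_n$ shows that $[S_i^*,S_j]|_{N^\perp}\in\cL^{\kappa,\infty}$. The theorem follows from \eqref{eq:blocks}.
\end{proof}

The two basic examples of analytic submodules give the algebraic and the geometric forms of the Arveson--Douglas conjecture.

\begin{corollary}
Let $t\in\mathbb R$. Let $N$ be either
\begin{enumerate}
\item the closure in $\cH_d^{(t)}\otimes\bC^r$ of a submodule of $\bC[z]\otimes\bC^r$ with zero variety $V$, or
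\item the space of functions in $\cH_d^{(t)}$ that vanish on $V\cap\bB$, where $V$ is an analytic subset of a neighborhood of $\ol\bB$.
\end{enumerate}
Then $N$ is $(d,\infty)$-essentially normal, and $N^\perp$ is $(\kappa,\infty)$-essentially normal for $\kappa=\max(1,\dim V)$.
\end{corollary}

\begin{remark}
For $\kappa\ge2$ the class $\cL^{\kappa,\infty}$ cannot be replaced by $\cL^\kappa$. Take $V=\bC^\kappa\times\{0\}$. On the polynomials of degree $n$ in $z_1,\dots,z_\kappa$, the self-commutators of the quotient add up to the scalar $(n+\kappa)\omega_{n+1}-n\omega_n\sim(\kappa-1)/n$. This space has dimension comparable to $n^{\kappa-1}$.
\end{remark}

\section{An ideal without approximate stable division}

Following \cite{BS}, an ideal $I\subseteq\bC[z]$ has the {\em approximate stable division property} if there are $f_1,\dots,f_k\in I$ and $A>0$ such that each $h\in I$ is a norm limit of sums $\sum g_if_i$, with $g_i\in\bC[z]$ and $\sum\|g_if_i\|\le A\|h\|$. In that case every bounded linear functional $\xi$ satisfies
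\begin{equation}\label{eq:dual}
\|\xi|_{\ol I}\|\le A\max_i\|\xi|_{\langle f_i\rangle}\| .
\end{equation}
We construct a surface that is tangent to the sphere along a real curve, on which the normal direction of the sphere is not a rational function of the point. For $x,y\in\bC$ put
\[
q=1+(x^2-1)^3+y^2,\qquad\varphi(x,y)=\frac1q\big(\sqrt3\,x^2,\ \sqrt2\,x^3,\ y,\ q-1\big).
\]

\begin{theorem}\label{thm:example}
For every $t>-5$, the prime ideal $I=\{f\in\bC[z_1,\dots,z_4]:f\circ\varphi=0\}$ fails the approximate stable division property in $\cH_4^{(t)}$. This includes the Drury--Arveson, Hardy and Bergman norms.
\end{theorem}

\begin{proof}
Apply the identity $2p^3+3p^2b-b^3=(2p-b)(p+b)^2$ with $p=|x|^2$ and $b=x^2+\bar x^2-1$. It gives
\begin{align*}
|q|^2(1-|\varphi|^2)&=2\re q-1-3|x|^4-2|x|^6-|y|^2\\
&=2\re(y^2)-|y|^2-(1+|x-\bar x|^2)(x^2+|x|^2+\bar x^2-1)^2 .
\end{align*}
Let $x$ lie on the hyperbola $\Gamma=\{x^2+|x|^2+\bar x^2=1\}$. Then $x\ne0$, $q(x,0)\neq0$, and $\zeta=\varphi(x,0)$ is on the sphere. Since $1-|\varphi|^2$ vanishes to second order at $(x,0)$, the range of $\varphi'(x,0)$ is orthogonal to $\zeta$. So for small $y>0$ the point $a=\varphi(x,y)$ lies in $\bB$, and
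\begin{equation}\label{eq:adm}
\delta:=\delta(a)\asymp y^2,\qquad|1-\ip a\zeta|\le C\delta .
\end{equation}
Let $\sigma=(t+5)/2$ and $\xi(h)=\delta\,(Rh)(a)$. Given $f_1,\dots,f_k\in I$, we choose $x$ so that \eqref{eq:dual} fails as $y\to0$.

We first bound the right side. For $h=gf_i$ we have $\nabla h(a)=g(a)\nabla f_i(a)$, so we may discard those $f_i$ with $(\nabla f_i)\circ\varphi=0$. For the others, write $(\nabla f_i)\circ\varphi=y^{n_i}v_i(x,y)$, where $v_i$ is a vector polynomial divided by a power of $q$, and $v_i(\cdot,0)\not\equiv0$.

Suppose that $v_i(x,0)$ is a nonzero multiple of $\bar\zeta$ for infinitely many $x\in\Gamma$. Comparing the first two coordinates, we find a rational function $\varrho$ with $\varrho(x)=\bar x$ at these points. Then $(2\varrho+x)^2=4-3x^2$ identically, which is impossible because the right side has simple zeros. We can therefore fix $x\in\Gamma$ such that no $v_i(x,0)$ belongs to $\bC\bar\zeta$.

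For $h=gf_i$ and small $y$, the restriction of $dh(a)$ to $a^\perp$ then has norm at least $c|\nabla h(a)|$. On the other hand, $|h(z)|\le\delta(z)^{-\sigma}\|h\|_t$, and Cauchy's estimate gives $\|dh(a)L_a\|\le C\delta^{-\sigma}\|h\|_t$. Thus $\delta^{1/2}|\nabla h(a)|\le C\delta^{-\sigma}\|h\|_t$, and
\begin{equation}\label{eq:upper}
\max_i\|\xi|_{\langle f_i\rangle}\|\le C\delta^{1/2-\sigma}.
\end{equation}

We now bound the left side from below. The rational map $\psi(z)=(\sqrt{3/2}\,z_2/z_1,\ z_3/(1-z_4))$ is a left inverse of $\varphi$ and is regular at $\zeta$. Clearing denominators in $\ip{z-\varphi(\psi(z))}\zeta$, we obtain $f\in I$ with $f(z)=\ip{z-\zeta}\zeta+O(|z-\zeta|^2)$. By \eqref{eq:adm}, $|f(z)|\le C|1-\ip z\zeta|\le C|1-\ip za|$ on $\bB$. Fix an integer $n>\sigma+1$, and put
\[
h=\delta^n(1-\ip za)^{-n}f\in\ol I .
\]
Choose an integer $l_0\ge0$ with $t+2l_0>-1$. For $l\le l_0$ we have $|R^lh|\le C\delta^n|1-\ip za|^{1-n-l_0}$. By \cite[Proposition 1.4.10]{Rud},
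\[
\|h\|_t^2\le C\delta^{2n}\int_\bB\frac{\delta(z)^{t+2l_0}\,dv(z)}{|1-\ip za|^{2n+2l_0-2}}\le C\delta^{2\sigma+2}.
\]
Also $\xi(h)=\delta\,(Rf)(a)$, and $(Rf)(a)\to1$. Hence $\|\xi|_{\ol I}\|\ge c\delta^{-\sigma}$. Together with \eqref{eq:upper}, this contradicts \eqref{eq:dual}.
\end{proof}

The ideal $I$ is not homogeneous. The example does not decide whether every homogeneous ideal has the stable division property.

\section{Appendix}

We prove the two division lemmas used in Lemma \ref{lem:local}. The first is a variant of \cite[Theorem C]{DFT1} and has the same proof scheme. Degreewise limits of ideals are also used in \cite{BD}, and division in $\ell^1$ norms in \cite{Sha}.

\begin{lemma}\label{lem:poly}
Given $d,r,r',m$, there are $m',C,c$ with the following property. Let $P$ be any $r\times r'$ matrix of polynomials of degree at most $m$, and let $g:\bB\to\bC^{r'}$ be holomorphic with $|g|+|Pg|\le1$. Then $g$ is a finite sum $\sum u_ip_i$ on $c\bB$, where the $u_i$ are holomorphic, $\sum\sup|u_i|\le C$, and the $p_i$ are vector polynomials of degree at most $m'$ with $|p_i|+|Pp_i|\le1$ on $\bB$.
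\end{lemma}

\begin{proof}
Otherwise, for each $\nu$ there is a matrix $P_\nu$ for which the assertion fails with $m'=C=1/c=\nu$. Add a variable $w_0$, and let $\Gamma_n^\nu$ consist of the homogenizations to degree $n$ of the polynomials $(p,P_\nu p)$ with $\deg p\le n-m$. These spaces form a graded submodule of $\bC[w_0,\dots,w_d]^{r'+r}$, and $\dim\Gamma^\nu_n$ does not depend on $\nu$. Passing to a subsequence, we may assume that $\Gamma_n^\nu\to\Gamma_n$ in the Grassmannian for every $n$. Then $\bigoplus\Gamma_n$ is again a graded submodule.

Order monomials first by position, and then lexicographically with $w_0>\dots>w_d$. Let $(\gamma_i)$ be a finite homogeneous Gr\"obner basis of $\bigoplus\Gamma_n$, with monic leading terms $\mu_i$. Give the variables positive weights $b_0\gg b_1\gg\dots\gg b_d$ and give the basis vectors suitable positive weights, so that $\|\gamma_i-\mu_i\|\le\frac14\|\mu_i\|$ in the weighted $\ell^1$ norm of the coefficients. By homogeneity we may take $b_0=1$. We may also take $b_1,\dots,b_d$ so small that this norm, on functions of $w_1,\dots,w_d$, is dominated by the supremum norm on $\bB$.

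Choose homogeneous $\gamma_i^\nu\in\bigoplus\Gamma_n^\nu$ of the same degree as $\gamma_i$ and converging to $\gamma_i$. For large $\nu$, $\|\gamma_i^\nu-\mu_i\|\le\frac12\|\mu_i\|$. Let $I_n$ be the span of the monomials of degree $n$ divisible by some $\mu_i$, so that $\dim I_n=\dim\Gamma_n=\dim\Gamma_n^\nu$. Write each such monomial in one fixed way as $w^\alpha\mu_i$, and send it to $w^\alpha\gamma_i^\nu$. The resulting linear map $\Theta:I_n\to\Gamma_n^\nu$ satisfies $\|\Theta x-x\|\le\frac12\|x\|$. It is therefore bijective, with $\|\Theta^{-1}\|\le2$.

Now set $w_0=1$, which preserves the norms of homogeneous polynomials. For every polynomial $p$ we get $(p,P_\nu p)=\sum u_i\gamma_i^\nu$, with $\sum\|u_i\|\le C\|(p,P_\nu p)\|$ and $C$ independent of $\nu$ and of $\deg p$. Apply this to the Taylor polynomials of $g$, and use Montel's theorem on the polydisc with radii $b_1,\dots,b_d$. The $\gamma_i^\nu$ are bounded and have fixed degrees, so the assertion holds for all large $\nu$ with fixed constants. This is a contradiction.
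\end{proof}

The second lemma is a standard consequence of two theorems of Malgrange \cite[Chapter VI]{Mal}. First, if $F$ is a real analytic matrix on an open set $U$, then $F\cdot C^\infty(U)^{r'}$ is closed in $C^\infty(U)^r$. Second, smooth germs are flat over real analytic germs, and hence over holomorphic germs.

\begin{lemma}\label{lem:tempered}
Let $F$ be holomorphic near $\ol\Omega$. There are $C$ and $n$ with the following property. If $A(w)=a+Lw$ is invertible and $A(\bB)\subseteq\Omega$, then every bounded $h\in\cM(A(\bB))$ equals $Fg$ on $A(\frac12\bB)$, with $g$ holomorphic and $|g|\le C\|L^{-1}\|^n\sup|h|$.
\end{lemma}

\begin{proof}
We prove the following by descending induction on $k\le d$, for all $F$. Given $0<\rho'<\rho\le1$ and $l$, there are $l',n,C$ such that every $\db$-closed $(0,k)$-form $h\in F\cdot C^\infty$ on $A(\rho\bB)$ equals $Fg$ on $A(\rho'\bB)$, with $g$ smooth and $\db$-closed, and
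\[
\|g\|_{C^l}\le C\|L^{-1}\|^n\|h\|_{C^{l'}} .
\]
The case $k=0$, together with Cauchy's estimates, is the lemma.

Choose $\rho'<\rho_2<\rho_1<\rho$. Transport a fixed cutoff by $A$, to get $\chi$ supported in $A(\rho\bB)$ and equal to $1$ on $A(\rho_1\bB)$. Its derivatives are bounded by powers of $\|L^{-1}\|$. Apply the first theorem of Malgrange and the open mapping theorem on a fixed neighborhood of $\ol\Omega$. We get $\chi h=Fg_0$, where $g_0$ satisfies a bound of the required form in any one prescribed norm $C^{l''}(\ol\Omega)$. If $k=d$, take $g=g_0$.

If $k<d$, let the columns of $F_1$ generate the sheaf $\ker F$ near $\ol\Omega$. On $A(\rho_1\bB)$ we have $F\db g_0=0$, so $\db g_0\in F_1\cdot C^\infty$ by flatness and a partition of unity. By induction, $\db g_0=F_1g_1$ on $A(\rho_2\bB)$ with $g_1$ closed. Pull back by $A$, and solve $\db v=g_1$ on a ball with interior estimates. Then $g=g_0-F_1v$ is closed and $Fg=h$ on $A(\rho'\bB)$. Each step costs finitely many derivatives and a power of $\|L^{-1}\|$, so the bound holds if $l''$ was chosen large enough.
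\end{proof}

\end{document}
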